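\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\pg}{\mathfrak{p}} \nc{\hg}{\mathfrak{h}}
\nc{\ngo}{\mathfrak{n}} \nc{\ug}{\mathfrak{u}} \nc{\lgo}{\mathfrak{l}} \nc{\qg}{\mathfrak{q}}
\nc{\mg}{\mathfrak{m}} \nc{\sg}{\mathfrak{s}} \nc{\zg}{\mathfrak{z}} \nc{\ag}{\mathfrak{a}}
\nc{\rg}{\mathfrak{r}} \nc{\sug}{\mathfrak{su}} \nc{\sog}{\mathfrak{so}}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\XX}{\mathbb{X}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\ip}{\langle\cdot,\cdot\rangle}
\nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14} \nc{\Bb}{\overline{B}}
\nc{\SO}{\mathrm{SO}} \nc{\SU}{\mathrm{SU}} \nc{\Gl}{\mathrm{GL}} \nc{\Sl}{\mathrm{SL}}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}} \nc{\tr}{\operatorname{tr}}
\nc{\Der}{\operatorname{Der}} \nc{\End}{\operatorname{End}} \nc{\Ricci}{\operatorname{Ric}}

\theoremstyle{plain}
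\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ricci pinching of homogeneous spaces]{Ricci pinching of homogeneous spaces and the Alekseevskii conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Alekseevskii conjecture remains true when the Einstein condition is replaced by a pinching condition on the Ricci curvature. There is a universal constant $c>0$ such that every connected homogeneous $n$-manifold with Ricci eigenvalues in $[-1-cn^{-11/4},-1]$ is a solvmanifold diffeomorphic to $\RR^n$. A polynomial dependence on $n$ is unavoidable. For unimodular groups we obtain a gap theorem which does not depend on the dimension: if the Hilbert--Schmidt norm of $\Ricci+I$ is at most $c$, then the space is symmetric. Hence a closed locally homogeneous manifold with Ricci eigenvalues in $[-1-cn^{-1/2},-1]$ is locally symmetric, and this exponent is optimal. All the estimates take place in a single tangent space. In the Einstein case they give a short algebraic proof of the conjecture, independent of the analytic proof of B\"ohm and Lafuente.
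\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

The study of noncompact homogeneous Einstein manifolds was guided for almost fifty years by Alekseevskii's conjecture (see \cite[7.57]{Bss}):

\begin{quote}
If a connected homogeneous Riemannian $n$-manifold satisfies $\Ricci=-I$, then it is diffeomorphic to $\RR^n$.
\end{quote}

Building on the theory of Einstein solvmanifolds \cite{Hbr,standard}, Lafuente and Lauret \cite{LL} reduced this problem, and its analogue for expanding Ricci solitons, to an equation on a homogeneous space of a reductive group. That equation was ruled out by algebraic means only in special cases (see \cite{Nkn,JP,AL}). B\"ohm and Lafuente \cite{BL23} finally proved the conjecture by a different route: they let a non-transitive subgroup act, and use elliptic equations on its compact orbit space. Together with \cite{BL22}, their theorem shows that the manifold is a simply connected solvable Lie group with a left-invariant metric.

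Negative Ricci curvature alone is not enough for this conclusion, as shown by $\Sl_3(\RR)$ and by certain groups with compact Levi factor (see \cite{DL,Wll}). It is therefore natural to ask how much Ricci pinching is needed. We are not aware of any previous bound on it. Compactness arguments, based for instance on \cite{BLS}, would give no control on the dependence on the dimension, and the proof in \cite{BL23} proceeds through a chain of equality cases.

Our main result is the following. Throughout the paper, $|\cdot|$ is the Hilbert--Schmidt norm and $S(A)=\unm(A+A^t)$.

\begin{theorem}\label{main}
There is a universal constant $c>0$ with the following property. Let $M^n=G/K$ be a homogeneous Riemannian manifold, where $G$ is a connected closed group of isometries. Let $d$ and $s$ be the dimension and the nilpotency step of the nilradical of $\ggo$. Assume that
\begin{equation}\label{hyp}
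|\Ricci+I-S(D_\pg)|\leq \frac{c}{1+d^{3/2}+s\,d^{5/4}}
\end{equation}
for some $D\in\Der(\ggo)$ with $D\kg=0$, where $D_\pg$ is the induced operator on $\ggo/\kg$. Then:
\begin{itemize}
\item A solvable subgroup of $G$ acts transitively on $M$, and the universal cover of $M$ is diffeomorphic to $\RR^n$.
\item If $D=0$, then $M$ is itself isometric to a simply connected solvable Lie group with a left-invariant metric.
\end{itemize}
\end{theorem}

Condition \eqref{hyp} says that $M$ is close to being an expanding semi-algebraic soliton, or close to being Einstein if $D=0$. For unimodular groups the dimension plays no role.

\begin{theorem}\label{unim}
There is a universal constant $c>0$ such that, if $M=G/K$ is as above, $G$ is unimodular and $|\Ricci+I|\leq c$, then $M$ is a symmetric space of noncompact type.
\end{theorem}

In terms of the eigenvalues of the Ricci operator, these results read as follows.

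\begin{corollary}\label{pinch}
There is a universal constant $c>0$ such that:
\begin{itemize}
\item[(i)] Any connected homogeneous $n$-manifold with Ricci eigenvalues in the interval $[-1-cn^{-11/4},-1]$ is a solvmanifold diffeomorphic to $\RR^n$.
\item[(ii)] Any closed locally homogeneous $n$-manifold with Ricci eigenvalues in the interval $[-1-cn^{-1/2},-1]$ is locally symmetric.
\end{itemize}
\end{corollary}

\begin{remark}
The examples in Section \ref{exa} show that the exponent in (ii) is optimal. They also show that $S^3\times\RR^{n-3}$ carries homogeneous metrics with $|\Ricci+I|=O(n^{-3/2})$ and Ricci eigenvalues $-1+O(n^{-2})$. Thus the term $d^{3/2}$ in \eqref{hyp}, which is the dominant one when $s\leq d^{1/4}$, cannot be improved. We do not know whether the term $s\,d^{5/4}$ is necessary, so the best exponent in (i) is only located between $2$ and $11/4$. The constant $c$ can be computed from the proofs, but we have not tried to optimize it.
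\end{remark}

\begin{remark}
We make no use of \cite{BL22,BL23}. When the left-hand side of \eqref{hyp} vanishes, we thus obtain a new proof of the Alekseevskii conjecture. By \cite{Jbl}, this covers simply connected expanding homogeneous Ricci solitons as well.
\end{remark}

The heart of the paper is a gap theorem for homogeneous spaces $U/K$ of reductive groups (Theorem \ref{gap}). The difficulty in this case is that the metric need not make any Cartan decomposition of $\ug$ orthogonal; the orthogonal Einstein case was settled in \cite{Nkn}. We choose the Cartan decomposition for which the projection from $U/K$ onto the symmetric space is harmonic, and we trace the Ricci tensor in two ways. The first trace is given by the Eells--Sampson formula \cite{ES}. The second one is taken with respect to the Cartan inner product of $\ug$, and turns out to be a sum of squares minus a constant (Lemma \ref{trace}). An elementary inequality in four real variables shows that the difference of the two traces controls the distance to the symmetric metric. The proof is completed by an indefinite version of the largest eigenvalue argument used for compact groups in \cite{Bhm}.

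In Section \ref{red} we reduce Theorem \ref{main} to the gap theorem. This is a quantitative version of the structure theorem in \cite{LL}. The test operators are taken from that paper, and what is added is Lemma \ref{tuple} and a lower bound for the stratum label (Lemma \ref{betamin}).

\section{Algebraic preliminaries}\label{pre}

We write $a\lesssim b$ if $a\leq Cb$ for a universal constant $C$. Symmetric bilinear forms are identified with symmetric operators, and norms of tensors are computed by summing over all ordered tuples of indices.

Let $G/K$ be a homogeneous Riemannian space, with $G$ connected and $K$ compact, and let $\ggo=\kg\oplus\pg$ be an $\Ad(K)$-invariant decomposition. We regard the metric $\ip$ as a positive semi-definite form on $\ggo$ with kernel $\kg$. The covariant derivative at the origin of the Killing field $Z^*$ defined by $Z\in\ggo$ is the $2$-form
\begin{equation}\label{N}
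N_Z(Y,Y'):=\la\nabla_YZ^*,Y'\ra=\unm\big(\la[Z,Y],Y'\ra-\la[Z,Y'],Y\ra-\la[Y,Y'],Z\ra\big),
\end{equation}
and the Ricci operator is
\begin{equation}\label{ricci}
\Ricci=\mathrm{M}-\unm B_\pg-S(\ad_\pg H)
\end{equation}
(see \cite[7.28, 7.38]{Bss}). Here $B_\pg$ is the restriction to $\pg$ of the Killing form $B$, the vector $H\in\pg$ is given by $\la H,Y\ra=\tr\ad Y$, and for an orthonormal basis $\{e_j\}$ of $\pg$,
\begin{equation}\label{M}
\la \mathrm{M}Y,Y\ra=-\unm\sum_j|[Y,e_j]|^2+\unc\sum_{j,k}\la[e_j,e_k],Y\ra^2.
\end{equation}
We denote by $\mathrm{M}_\mu$ the operator attached in this way to any skew-symmetric bracket $\mu$ on a Euclidean space. It satisfies $\la \mathrm{M}_\mu,A\ra=\unc\la\pi(A)\mu,\mu\ra$, where $\pi(A)\mu=A\mu(\cdot,\cdot)-\mu(A\cdot,\cdot)-\mu(\cdot,A\cdot)$. In particular,
\begin{equation}\label{der}
\la \mathrm{M}_\mu,A\ra=0,\qquad \la \mathrm{M}_\mu,[A,A^t]\ra=\unc|\pi(A^t)\mu|^2\geq 0,\qquad\forall A\in\Der(\mu).
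\end{equation}

Part (i) of the next lemma says that a tuple of matrices with small moment map almost minimizes the norm in its conjugacy class. It is a version of the weight margin estimates in \cite{BFG}, for which we give a direct proof.

\begin{lemma}\label{tuple}
Let $V$ be a Euclidean space of dimension $d$.
\begin{itemize}
\item[(i)] If $A_1,\dots,A_m\in\End(V)$ and $\tau=\sum[A_i,A_i^t]$, then
$$
\sum|hA_ih^{-1}|^2\geq\sum|A_i|^2-d^{3/2}|\tau|,\qquad\forall h\in\Gl(V).
$$
\item[(ii)] If $h$ is positive definite and $A\in\End(V)$, then $u\mapsto|S(h^uAh^{-u})|$ is a convex function.
\end{itemize}
\end{lemma}

\begin{proof}
By polar decomposition, we may assume in both parts that $h$ is diagonal in an orthonormal basis, with entries $e^{z_a/2}$, $z_1\leq\dots\leq z_d$.

Define $z'_1=0$ and $z'_{a+1}-z'_a=\min\{z_{a+1}-z_a,1\}$. We claim that $e^{z_a-z_b}-1\geq z'_a-z'_b$ for all $a,b$. This is clear for $a\geq b$. For $a<b$ it holds because $z'_a-z'_b$ either equals $z_a-z_b$ or is at most $-1$. Hence, if $w_{ab}=\sum_i(A_i)_{ab}^2$,
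$$
\sum w_{ab}(e^{z_a-z_b}-1)\geq\sum w_{ab}(z'_a-z'_b)=\sum z'_a\tau_{aa}\geq-d^{3/2}|\tau|,
$$
which is (i).

Each entry $f(u)$ of $S(h^uAh^{-u})$ satisfies $f''=\unc(z_a-z_b)^2f$, so $|f|$ is convex. The Euclidean norm of a vector of nonnegative convex functions is convex, and (ii) follows.
\end{proof}

\begin{lemma}\label{elem}
Let $a,\nu\in\RR$, $p>0$, $r\geq1$, and set $q=r(a^2+\nu^2)-2a\nu\geq0$. Then
$$
(\nu-2ra)^2+2|a|\sqrt{pq}+p^2a^2\geq 2rp\,a^2.
$$
\end{lemma}

\begin{proof}
We may assume that $a=1$. If $\nu\leq1$, then $(\nu-2r)^2\geq r^2$ and we are done. If $\nu\geq1$, then $q\geq r(\nu-1)^2$. With $b=\min\{p,r\}\leq\sqrt{pr}$, the left-hand side is thus at least
$$
(\nu-2r)^2+2b(\nu-1)+p^2\geq 2b(2r-1)-b^2+p^2.
$$
For $b=p$ this equals $4rp-2p\geq2rp$. For $b=r$ it equals $3r^2-2r+p^2\geq r^2+p^2\geq 2rp$.
\end{proof}

\section{Harmonic Cartan decompositions}\label{harm}

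In this section and the next, $U/K$ is a homogeneous Riemannian space, not necessarily effective, such that $U$ is connected, $K$ is compact, and $\ug=\zg\oplus\sg$ is reductive, with center $\zg$ and $\sg=[\ug,\ug]$. Note that $H=0$. We denote by $B$ the Killing form of $\ug$.

By a {\it Cartan decomposition} $\ug=\lgo\oplus\qg$ we mean the decomposition into $(+1)$- and $(-1)$-eigenspaces of an involutive automorphism $\theta$ which restricts to a Cartan involution of $\sg$, and such that $\kg\subset\lgo$. We write $Z=Z_\lgo+Z_\qg$ accordingly. An $\ad\ug$-invariant symmetric form $\gamma$ on $\ug$ will be called {\it admissible} if $\gamma(\lgo,\qg)=0$, $\gamma\leq0$ on $\lgo$, $\gamma\geq0$ on $\qg$, and
$$
\Bb:=\unm B+\gamma
$$
is nondegenerate. A reader interested only in semisimple groups may take $\gamma=0$. Then $Q:=-\Bb(\cdot,\theta\cdot)$ is an inner product on $\ug$, and the $Q$-adjoint of $\ad Z$ is $-\ad\theta Z$. We define a positive semi-definite form on the tangent space $\ug/\kg$ by
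$$
C_\gamma(Y,Y):=\gamma(Y_\qg,Y_\qg).
$$

Let $\XX$ be the simply connected symmetric space associated with $(\ug,\theta)$ and $Q|_\qg$. Its sectional curvature on a $Q$-orthonormal pair $Y,Y'\in\qg$ is $-|[Y,Y']|_Q^2$. Let $\Phi$ be the natural equivariant map from the universal cover of $U/K$ onto $\XX$, so that $d\Phi(Y)=Y_\qg$ at the origin. The Killing fields defined by $Z\in\ug$ on the two spaces are $\Phi$-related, and the one on $\XX$ has covariant derivative $\ad Z_\lgo$ at the origin. Therefore
\begin{equation}\label{hess}
(\nabla d\Phi)(Y,Z)=[Z_\lgo,Y_\qg]-(\nabla_YZ^*)_\qg.
\end{equation}
Let $\{e_j\}$ be an orthonormal basis of an $\Ad(K)$-invariant complement of $\kg$. By \eqref{N} and unimodularity, $\sum\nabla_{e_j}e_j^*=0$. So $\Phi$ is harmonic if and only if
\begin{equation}\label{harmonic}
\sum_j[e_j,\theta e_j]=0.
\end{equation}
In particular, this condition does not depend on the complement.

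\begin{definition}
A Cartan decomposition is {\it harmonic} if \eqref{harmonic} holds.
\end{definition}

\begin{lemma}\label{exist}
If $\zg=\zg_0\oplus\ag$ and $\kg\subset\zg_0\oplus\sg$, then there is a harmonic Cartan decomposition with $\zg_0\subset\lgo$ and $\ag\subset\qg$.
\end{lemma}

\begin{proof}
The Cartan involutions of $\sg$ form a symmetric space of noncompact type (or a point). Hence the closed set $\mathcal{C}$ of those commuting with $\Ad(K)$ is nonempty. Extend each $\theta\in\mathcal{C}$ by $I$ on $\zg_0$ and $-I$ on $\ag$; then $\theta=I$ on $\kg$.

The function $f(\theta)=-\sum B(e_j,\theta e_j)$ is proper on $\mathcal{C}$. Indeed, since $\kg$ and the $e_j$ span $\ug$, a bound on $f$ bounds the inner products $-B(\cdot,\theta\cdot)$ on $\sg$, and these all have the same determinant. Let $\theta$ be a minimum of $f$. The vector $V=\sum[e_j,\theta e_j]\in\qg\cap\sg$ is fixed by $K$, so the curve $e^{u\ad V}\theta e^{-u\ad V}$ stays in $\mathcal{C}$. The derivative of $f$ along it at $u=0$ is $2B(V,V)$, and thus $V=0$.
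\end{proof}

From now on we fix a harmonic Cartan decomposition and an admissible form $\gamma$. We identify the tangent space with the $Q$-orthogonal complement $\mg$ of $\kg$. It contains $\qg$, and it is also the $\Bb$-orthogonal complement of $\kg$. For $Z\in\ug$ we define a $2$-form on $\mg$ by
\begin{align}
\omega_Z(Y,Y')&:=N_Z(Y,Y')-\la[Z,Y_\qg],Y'\ra+\la[Z,Y'_\qg],Y\ra \label{om1}\\
&\phantom{:}=\unm\big(\la[Z,\theta Y],Y'\ra-\la[Z,\theta Y'],Y\ra-\la[Y,Y'],Z\ra\big). \label{om2}
\end{align}
Norms without a subscript always refer to $\ip$.

\begin{lemma}\label{trace}
If $\{Z_a\}$ and $\{Y_i\}$ are $Q$-orthonormal bases of $\ug$ and $\qg$, respectively, then
$$
\sum_a\Ricci(Z_a,Z_a)=\sum_a|\omega_{Z_a}|^2-\sum_iB(Y_i,Y_i).
$$
\end{lemma}

\begin{proof}
Write $\ip=Q(x\,\cdot,\cdot)$. Both sides are independent of the bases, so we may assume that $xZ_a=x_aZ_a$. Let $J$ be the set of indices with $x_j>0$. The vectors $e_j=x_j^{-1/2}Z_j$, $j\in J$, form an orthonormal basis of $\mg$. Set $c_{jk}^a=Q([Z_j,Z_k],Z_a)$. By \eqref{om2},
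$$
\omega_Z(Y,Y')=\unm Q\big(Z,[xY,Y']+[Y,xY']-x[Y,Y']\big).
$$
Therefore, summing over $j,k\in J$ and all $a$,
$$
\sum_a|\omega_{Z_a}|^2=\unc\sum(c_{jk}^a)^2\,\frac{(x_j+x_k-x_a)^2}{x_jx_k}.
$$
On the other hand, \eqref{ricci} and \eqref{M} give
$$
\sum_a\Ricci(Z_a,Z_a)=\sum(c_{jk}^a)^2\Big(\frac{x_a^2}{4x_jx_k}-\frac{x_a}{2x_j}\Big)-\unm\sum_{j\in J}B(Z_j,Z_j).
$$
The first expression minus the second equals
$$
\unm\sum(c_{jk}^a)^2\Big(1+\frac{x_k-x_a}{x_j}\Big)+\unm\sum_{j\in J}B(Z_j,Z_j).
$$
Here we may let $k$ run over all indices. Indeed, $x$ commutes with $\ad\kg$, so $k\notin J$ and $c_{jk}^a\ne0$ imply that $x_k=0$ and $x_a=x_j$. After doing so,
$$
\sum(c_{jk}^a)^2\,\frac{x_k-x_a}{x_j}=\sum_{j\in J}\tr\big(x\ad[e_j,\theta e_j]\big)=0
$$
by \eqref{harmonic}. What remains is $\unm\sum_{j\in J}\big(|\ad Z_j|_Q^2+B(Z_j,Z_j)\big)$. This is the $Q$-trace of the quadratic form $Z\mapsto B(Z_\qg,Z_\qg)$, and the lemma follows.
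\end{proof}

The kernel $\lgo/\kg$ of $d\Phi$ and its orthogonal complement for $\ip$ will be called {\it vertical} and {\it horizontal}, respectively. By the singular value decomposition, there are an orthonormal basis $\{e_i\}$ of the horizontal space and a $Q$-orthonormal basis $\{Y_i\}$ of $\qg$ such that
$$
(e_i)_\qg=\sigma_iY_i,\qquad\sigma_i>0.
$$

\begin{lemma}\label{bochner}
The following hold:
\begin{itemize}
\item[(i)] $-\sum_i\sigma_i^2\Ricci(e_i,e_i)=|\nabla d\Phi|^2+\sum_{i,j}\sigma_i^2\sigma_j^2\,|[Y_i,Y_j]|_Q^2$.
\item[(ii)] The largest eigenvalue of $C_\gamma$ is at most $1+|\Ricci+I-C_\gamma|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Psi$ be a harmonic map, let $P$ be the pullback of the metric of its target, and let $R'$ be the curvature of the target. The Weitzenb\"ock formula of \cite{ES} states that
$$
\unm(\tr\nabla^2P)(Y,Y)=|(\nabla d\Psi)(\cdot,Y)|^2+P(\Ricci Y,Y)-\tr R'(d\Psi\,\cdot,d\Psi Y,d\Psi Y,d\Psi\,\cdot).
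$$
For $\Psi=\Phi$ the function $\tr P$ is constant by homogeneity, and (i) follows by taking traces.

For (ii), note that $\gamma|_\qg$ defines a parallel semi-definite form on $\XX$. Thus $C_\gamma=P$, where $\Psi$ is the composition of $\Phi$ with the projection onto a factor of $\XX$, suitably rescaled. The largest eigenvalue $\lambda$ of $P$ is constant, so the left-hand side above is nonpositive on a corresponding unit eigenvector $Y$. The target has nonpositive curvature, hence $\lambda\Ricci(Y,Y)\leq0$. If $\lambda>0$, it follows that $(\Ricci+I-C_\gamma)(Y,Y)\leq1-\lambda$.
\end{proof}

\section{A gap theorem for reductive groups}\label{gapsec}

We keep the notation of Section \ref{harm}. Our aim here is to prove the following result.

\begin{theorem}\label{gap}
There is a universal constant $\varepsilon_0>0$ such that if $|\Ricci+I-C_\gamma|\leq\varepsilon_0$ for a harmonic Cartan decomposition $\ug=\lgo\oplus\qg$ and an admissible form $\gamma$, then $\kg=\lgo$.
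\end{theorem}

Set $\varepsilon=|\Ricci+I-C_\gamma|$. Choose a $Q$-orthonormal basis $\{X_a\}$ of $\lgo$ which is orthogonal for $\ip$, and put $t_a=|X_a|^2$. Thus $t_a=0$ exactly when $X_a\in\kg$. We have
$$
Y_i=\sigma_i^{-1}e_i+v_i,\qquad\text{with $v_i$ vertical}.
$$
We shall use the quantities
\begin{gather*}
|v|^2=\sum|v_i|^2,\qquad \psi_i=(\sigma_i-\sigma_i^{-1})^2,\qquad \gamma_i=\gamma(Y_i,Y_i)\geq 0,\\
b^a_{ij}=Q([X_a,Y_j],Y_i)=-b^a_{ji},\qquad \alpha_a=\sum_{i,j}(b^a_{ij})^2.
\end{gather*}
Up to sign, the $b_{ij}^a$ are also the coordinates of $[Y_i,Y_j]$. From the definition of $Q$,
\begin{equation}\label{norm}
\sum_{a,j}(b^a_{ij})^2=\unm B(Y_i,Y_i)=1-\gamma_i,\qquad\alpha_a\leq-B(X_a,X_a)\leq2.
\end{equation}

The first step shows that $\Phi$ is almost a Riemannian submersion with small fibers.

\begin{proposition}\label{close}
If $\varepsilon$ is smaller than a universal constant, then
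$$
\sum_i\psi_i+|v|^2+\sum_i|\omega_{Y_i}|^2+\sum_at_a\lesssim\varepsilon^2,\qquad\text{and}\qquad|\omega_{X_a}|\lesssim1\quad\forall a.
$$
\end{proposition}

\begin{proof}
Consider the symmetric tensor on the tangent space given by
$$
T=\sum_aX_a\otimes X_a+\sum_iY_i\otimes Y_i-\sum_i\sigma_i^2\,e_i\otimes e_i,
$$
and set
\begin{equation}\label{defDelta}
\Delta:=\la\Ricci+I-C_\gamma,T\ra\leq\varepsilon|T|.
\end{equation}
We will show that $\Delta\geq0$ and $|T|\lesssim\sqrt\Delta+\Delta$.

By Lemma \ref{trace} and Lemma \ref{bochner}, (i),
\begin{align*}
\la\Ricci,T\ra&=\sum_a|\omega_{X_a}|^2+\sum_i|\omega_{Y_i}|^2+|\nabla d\Phi|^2+\sum_{a,i,j}(b^a_{ij})^2(\sigma_i^2\sigma_j^2-2),\\
\la I-C_\gamma,T\ra&=\sum_at_a+|v|^2+\sum_i(\sigma_i^{-2}-\sigma_i^2)+\sum_i\gamma_i(\sigma_i^4-1).
\end{align*}
Fix $a,i,j$ and abbreviate
$$
b=b^a_{ij},\quad \nu=N_{X_a}(e_j,e_i),\quad p=\sigma_i\sigma_j,\quad r=\unm\Big(\frac{\sigma_i}{\sigma_j}+\frac{\sigma_j}{\sigma_i}\Big),\quad q=r(b^2+\nu^2)-2b\nu.
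$$
Both $b$ and $\nu$ are skew-symmetric in $i,j$. By \eqref{om1} and \eqref{hess},
$$
\omega_{X_a}(e_j,e_i)=\nu-2rb,\qquad Q\big((\nabla d\Phi)(e_j,X_a),Y_i\big)=\sigma_jb-\sigma_i\nu.
$$
Averaging over the exchange of $i$ and $j$, we obtain
$$
|\omega_{X_a}|^2\geq\sum_{i,j}(\nu-2rb)^2,\qquad \sum_j|(\nabla d\Phi)(e_j,X_a)|^2=\sum_{i,j}pq.
$$
If $t_a=0$, the last sum vanishes, and we interpret $pq/t_a$ as $0$. Since $\nabla d\Phi$ is symmetric,
$$
|\nabla d\Phi|^2\geq\sum_{a,i,j}\frac{2pq}{t_a}.
$$
Moreover, \eqref{norm} gives $\sum_i(1-\gamma_i)(\sigma_i^{-2}-\sigma_i^2)=\sum_{a,i,j}b^2(r/p-rp)$, and we have $\sigma_i^4-1+\sigma_i^{-2}-\sigma_i^2=\psi_i+(\sigma_i^2-1)^2$. Altogether,
\begin{equation}\label{Delta}
\Delta\geq\sum_a\Delta_a+\sum_i\gamma_i\psi_i+|v|^2+\sum_i|\omega_{Y_i}|^2,
\end{equation}
where
$$
\Delta_a:=|\omega_{X_a}|^2+t_a+\sum_{i,j}\Big(\frac{2pq}{t_a}+b^2\big(p^2-rp+\tfrac rp-2\big)\Big).
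$$

We bound $\Delta_a$ from below in two ways. First, use $\frac{2pq}{t_a}+\unm t_ab^2\geq2|b|\sqrt{pq}$, Lemma \ref{elem}, and the identity $rp+\frac rp-2=\unm(\psi_i+\psi_j)$. This gives
\begin{equation}\label{low1}
\Delta_a\geq(1-\unm\alpha_a)t_a+\unm\sum_{i,j}b^2(\psi_i+\psi_j)\geq0.
\end{equation}
Second, use $\frac{2pq}{t_a}+\tfrac18t_ab^2\geq|b|\sqrt{pq}$ and one half of the inequality in Lemma \ref{elem}. Since $\alpha_a\leq2$, this gives
\begin{equation}\label{low2}
\Delta_a\geq\unm|\omega_{X_a}|^2+\tfrac34t_a-4.
\end{equation}
From \eqref{Delta}, \eqref{low1} and \eqref{norm} we get $\sum\Delta_a\leq\Delta$ and
\begin{equation}\label{low3}
\sum_i\psi_i+|v|^2+\sum_i|\omega_{Y_i}|^2+\sum_a(1-\unm\alpha_a)t_a\leq\Delta.
\end{equation}
In particular $\sigma_i^{\pm2}\leq2+\Delta$, and the eigenvalues of the matrix $\la Y_i,Y_j\ra=\sigma_i^{-2}\delta_{ij}+\la v_i,v_j\ra$ are at most $2+\Delta$.

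Next we estimate $\sum t_a$. If $t_a>0$, then by \eqref{om2} the part of $\omega_{Y_i}(Y_j,X_a)$ which is skew-symmetric in $i,j$ is $-\unm\la[Y_i,Y_j],X_a\ra=\pm\unm t_ab^a_{ij}$. Hence
$$
\unc t_a^2\alpha_a\leq\sum_{i,j}\omega_{Y_i}(Y_j,X_a)^2\leq(2+\Delta)\sum_i|\omega_{Y_i}(\cdot,X_a)|^2.
$$
Dividing by $t_a$ and summing, we get $\sum t_a\alpha_a\leq4(2+\Delta)\Delta$. Together with \eqref{low3}, this yields
\begin{equation}\label{sumt}
\sum_at_a\lesssim\Delta+\Delta^2.
\end{equation}
If $t_a\geq8$, then $t_a\leq4\Delta_a$ by \eqref{low2}. Therefore $\sum t_a^2\leq8\sum t_a+16\Delta^2\lesssim\Delta+\Delta^2$.

Finally, we have
$$
T=\sum_aX_a\otimes X_a+\sum_i(\sigma_i^{-2}-\sigma_i^2)\,e_i\otimes e_i+\sum_i\sigma_i^{-1}(e_i\otimes v_i+v_i\otimes e_i)+\sum_iv_i\otimes v_i.
$$
The squared norms of these four terms are at most $\sum t_a^2$, $\sum\psi_i(\psi_i+4)$, $2(2+\Delta)|v|^2$ and $|v|^4$, respectively. Thus $|T|\lesssim\sqrt\Delta+\Delta$, and \eqref{defDelta} implies that $\Delta\lesssim\varepsilon^2$ when $\varepsilon$ is small. The proposition now follows from \eqref{low2}, \eqref{low3} and \eqref{sumt}.
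\end{proof}

\begin{remark}
For $\varepsilon=0$ we get $t_a=0$ for all $a$, that is, $\kg=\lgo$. With $\gamma=0$, this already proves the Alekseevskii conjecture for semisimple groups.
\end{remark}

When $\varepsilon>0$, we still have to exclude fibers which are small but nontrivial. Let $\{f_i\}$ be an orthonormal basis of $\mg$ such that
$$
\Bb(f_i,f_j)=\delta_{ij}/\xi_i,\qquad\xi_i\in\RR\smallsetminus\{0\}.
$$
The numbers $c_{ijk}=\Bb([f_i,f_j],f_k)$ are totally skew-symmetric, and $\la[f_i,f_j],f_k\ra=\xi_kc_{ijk}$. If $W$ runs over a $Q$-orthonormal basis of $\kg$, then
$$
B(f_i,f_i)=\tr(\ad_\mg f_i)^2+2\sum_W\Bb([f_i,W],[f_i,W]).
$$
Thus \eqref{ricci} and \eqref{M} become
\begin{equation}\label{ricdiag}
\Ricci(f_i,f_i)=-\sum_W\Bb([f_i,W],[f_i,W])+\unc\sum_{j,k}c_{ijk}^2\big(\xi_i^2-(\xi_j-\xi_k)^2\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{gap}]
Assume that $\kg\ne\lgo$, so that some $\xi_i$ is negative, and let $\xi_1$ be the smallest of the $\xi_i$. We take $\varepsilon$ so small that Proposition \ref{close} applies and $\unm\leq\sigma_i\leq2$ for all $i$. We will obtain contradictory bounds for $\Ricci(f_1,f_1)$.

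Consider \eqref{ricdiag} for $i=1$. The first term is nonnegative, because the eigenspaces of $\Bb$ are $\ad\kg$-invariant. So are the summands with $\xi_j,\xi_k<0$, by the choice of $\xi_1$. For the remaining ones, we note that by \eqref{N},
$$
N_{f_k}(f_1,f_j)=\unm c_{1jk}(\xi_1+\xi_j-\xi_k),
$$
and that $(\xi_j-\xi_k)^2\leq(\xi_1+\xi_j-\xi_k)^2$ whenever $\xi_j\leq\xi_k$. Hence
\begin{equation}\label{riclow}
\Ricci(f_1,f_1)\geq-2\sum_{\xi_k>0}|N_{f_k}|^2.
\end{equation}
The coordinates of $f_k$ in the basis $\{Y_i,X_a\}$ of $\ug$ are
$$
Q(f_k,Y_i)=\sigma_i\la f_k,e_i\ra,\qquad Q(f_k,X_a)=-\xi_k^{-1}\la f_k,X_a\ra.
$$
If $\xi_k>0$, then $\xi_k^{-1}=\Bb(f_k,f_k)\leq|(f_k)_\qg|_Q^2\leq4$. Since $N_Z$ is linear in $Z$, it follows that
$$
\sum_{\xi_k>0}|N_{f_k}|^2\lesssim\sum_i|N_{Y_i}|^2+\sum_at_a|N_{X_a}|^2.
$$
By \eqref{om1}, $|N_Z|^2\lesssim|\omega_Z|^2+\sum_j|[Z,Y_j]|^2$. Furthermore,
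$$
\sum_{i,j}|[Y_i,Y_j]|^2=\sum_at_a\alpha_a,\qquad\sum_j|[X_a,Y_j]|^2\lesssim\alpha_a\leq2.
$$
Proposition \ref{close} therefore gives $\sum|N_{Y_i}|^2\lesssim\varepsilon^2$ and $|N_{X_a}|\lesssim1$. As $\sum t_a\lesssim\varepsilon^2$, we conclude from \eqref{riclow} that
\begin{equation}\label{contr}
-\Ricci(f_1,f_1)\lesssim\varepsilon^2.
\end{equation}

On the other hand, let $Y=(f_1)_\qg$. Then $\la f_1,Y\ra=\xi_1|Y|_Q^2\leq0$. The vectors $f_1$ and $Y$ have the same horizontal part, whose norm is at least $\unm|Y|_Q$, and the vertical part of $Y$ has norm at most $|v|\,|Y|_Q$. Hence $|Y|_Q\leq4|v|$, and so $C_\gamma(f_1,f_1)\leq|Y|_Q^2\lesssim\varepsilon^2$. Since
$$
\Ricci(f_1,f_1)\leq-1+\varepsilon+C_\gamma(f_1,f_1),
$$
this contradicts \eqref{contr} if $\varepsilon$ is smaller than a universal constant.
\end{proof}

\section{Structure of almost solitons and proof of the main results}\label{red}

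Let $M=G/K$ and $D$ be as in Theorem \ref{main}; we do not assume \eqref{hyp} yet. Following \cite{LL}, let $\pg$ be the orthogonal complement of $\kg$ for the Killing form of $\ggo$. It contains the nilradical $\ngo$, and we decompose it orthogonally as $\pg=\hg\oplus\ngo$. If $N$ is the connected subgroup with Lie algebra $\ngo$, then $U=G/N$ has reductive Lie algebra $\ug=\ggo/\ngo\simeq\kg\oplus\hg$. We denote by $\Ricci_\ug$ the Ricci operator of $G/KN$ with the metric $\ip|_{\hg\times\hg}$.

For $Y,Y'\in\hg$, let $A_Y=\ad Y|_\ngo$ and let $\lambda(Y,Y')$ be the $\ngo$-component of $[Y,Y']$. In this section $\{e_i\}$ is an orthonormal basis of $\hg$, and
$$
\tau:=\sum_i[A_{e_i},A_{e_i}^t],\qquad C(Y,Y):=|S(A_Y)|^2.
$$
Set
$$
E:=\Ricci+I-S(D_\pg),\qquad\delta:=|E|,\qquad F:=S(\ad_\pg H+D_\pg),
$$
so that, by \eqref{ricci},
\begin{equation}\label{eq}
\mathrm{M}-\unm B_\pg=-I+F+E.
\end{equation}
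If $\mu$ is the bracket of $\ngo$, then by \eqref{M} the diagonal blocks of the left-hand side are
\begin{align}
(\mathrm{M}-\unm B_\pg)|_\ngo&=\mathrm{M}_\mu+\unm\tau+\Lambda_\ngo,\label{blockn}\\
(\mathrm{M}-\unm B_\pg)|_\hg&=\Ricci_\ug-C-\Lambda_\hg.\label{blockh}
\end{align}
Here $\Lambda_\ngo(X,X)=\unc\sum\la\lambda(e_i,e_j),X\ra^2$ and $\Lambda_\hg(Y,Y)=\unm\sum|\lambda(Y,e_i)|^2$. These forms are positive semi-definite, with traces $\unc|\lambda|^2$ and $\unm|\lambda|^2$.

Let $\beta^+$ be the operator on $\ngo$ provided by Theorem \ref{strata}, extended by zero on $\hg$.

\begin{lemma}\label{small}
We have
$$
|F-\beta^+|\leq\delta,\qquad|\lambda|^2\leq(1+s^2d)\,\delta^2,\qquad|\tau|\leq5\delta+\unm|\lambda|^2.
$$
\end{lemma}

\begin{proof}
The vector $H$ is fixed by $K$. So the derivation $D'=\ad H+D$ vanishes on $\kg$, and being skew-symmetric for the Killing form, it preserves $\pg$. Thus $\la B_\pg,F\ra=0$, and $\la\mathrm{M},F\ra=0$ by \eqref{der}. Pairing \eqref{eq} with $F$ gives
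$$
|F|^2=\tr F-\la E,F\ra.
$$
Any derivation maps the radical into $\ngo$ and is traceless on the semisimple quotient. Hence $\tr F=\tr D'|_\ngo=\la F,\beta^+\ra$, by Theorem \ref{strata}, (iii). Pairing \eqref{eq} with $\beta^+$ then gives
$$
P:=\la\mathrm{M}_\mu,\beta^+\ra+\unm\la\tau,\beta^+\ra+\la\Lambda_\ngo,\beta^+\ra=\tr F-\tr\beta^++\la E,\beta^+\ra,
$$
and the three summands in $P$ are nonnegative by Theorem \ref{strata}. Since $|\beta^+|^2=\tr\beta^+$, these identities add up to
$$
|F-\beta^+|^2+P=\la E,\beta^+-F\ra.
$$
Therefore $|F-\beta^+|\leq\delta$ and $P\leq\unc\delta^2$. The bound for $|\lambda|^2$ now follows from Lemma \ref{betamin}.

Finally, we pair \eqref{eq} with $\tau$. We have $\tr\tau=0$ and $\la\beta^+,\tau\ra\leq\unm\delta^2$, and $\la\mathrm{M}_\mu,\tau\ra\geq0$ by \eqref{der}. So \eqref{blockn} yields
$$
\unm|\tau|^2\leq\unm\delta^2+\big(2\delta+\unc|\lambda|^2\big)|\tau|,
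$$
which implies the last estimate.
\end{proof}

We now choose a Cartan decomposition and an admissible form for $\ug=\zg\oplus\sg$. Let $W=\bigoplus W_j$ be the sum of the factors of a composition series of the $\ggo$-module $\ngo$. The ideal $\ngo$ acts trivially on $W$, so we obtain a representation $\rho$ of $\ug$. By Schur's lemma, each $Z\in\zg$ acts on $W_j$ as a real scalar $\chi_j(Z)$ plus either zero or a multiple of a complex structure. Let $\zg_0=\bigcap\ker\chi_j$, and let $\ag$ be a complement of $\zg_0$ in $\zg$. Since $\kg$ and $\sg$ act on each $W_j$ by traceless operators, $\kg\subset\zg_0\oplus\sg$. Let $\ug=\lgo\oplus\qg$ be the harmonic Cartan decomposition given by Lemma \ref{exist}.

As is well known, $W$ has an inner product such that the $W_j$ are orthogonal, $\rho(\qg\cap\sg)$ is symmetric, and $\rho(\lgo\cap\sg)$ and all the operators $\rho(Z)|_{W_j}-\chi_j(Z)I$, $Z\in\zg$, are skew-symmetric. It is obtained by averaging on $W_j\otimes\CC$ over the compact group generated by the latter operators, $i\rho(\qg\cap\sg)$ and complex conjugation.

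Define $\gamma$ by declaring $\sg$, $\ag$ and $\zg_0$ to be orthogonal, and by taking $\tr\rho(\cdot)\rho(\cdot)$ on $\sg$, $\sum(\dim W_j)\chi_j^2$ on $\ag$, and any negative definite form on $\zg_0$. Then $\gamma$ is admissible, and by \eqref{harmonic},
\begin{equation}\label{rho}
C_\gamma(Y,Y)=|S(\rho(Y))|^2,\qquad\sum_i[\rho(e_i),\rho(e_i)^t]=-\rho\Big(\sum_i[e_i,\theta e_i]\Big)=0.
\end{equation}

\begin{lemma}\label{CC}
If $\eta:=d^{3/2}|\tau|$, then for every orthonormal basis $\{e_i\}$ of $\hg$,
$$
\sum_i\Big(\sqrt{C(e_i,e_i)}-\sqrt{C_\gamma(e_i,e_i)}\Big)^2\leq\eta.
$$
\end{lemma}

\begin{proof}
For $h\in\Gl(\ngo)$ set
$$
C_h(Y,Y)=|S(hA_Yh^{-1})|^2=\unm|hA_Yh^{-1}|^2+\unm\tr\rho(Y)^2.
$$
In a suitable orthonormal basis, the operators $hA_Yh^{-1}$ are block triangular, with diagonal part simultaneously conjugate to the $\rho(Y)$. Hence \eqref{rho} and Lemma \ref{tuple}, (i), applied to the $\rho(e_i)$, show that
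$$
\tr C_h\geq\tr C_\gamma,\qquad\forall h\in\Gl(\ngo).
$$
By rescaling the blocks, we can make the off-diagonal part tend to zero. So there is a sequence $h_k$, which we can take positive definite, such that $C_{h_k}\to C_\gamma$. Lemma \ref{tuple}, (i), applied now to the $A_{e_i}$, gives $\tr C-\tr C_\gamma\leq\unm\eta$. By Lemma \ref{tuple}, (ii),
$$
\tr C_\gamma\leq\tr C_{h_k^{1/2}}\leq\unm(\tr C+\tr C_{h_k})-\unc\sum_i\Big(\sqrt{C(e_i,e_i)}-\sqrt{C_{h_k}(e_i,e_i)}\Big)^2.
$$
The lemma follows by letting $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume \eqref{hyp}, with $c<1$. By Lemma \ref{small}, we have $\delta\leq c$, $|\lambda|^2\lesssim c$ and $\eta\lesssim c$. By \eqref{eq} and \eqref{blockh},
$$
\Ricci_\ug+I-C_\gamma=(C-C_\gamma)+\Lambda_\hg+(F-\beta^++E)|_\hg.
$$
Let $\varepsilon$ be the norm of the left-hand side. We apply Lemma \ref{CC} to a basis which diagonalizes $C-C_\gamma$, and use that $C_\gamma\leq(1+\varepsilon)I$ by Lemma \ref{bochner}, (ii). This gives
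$$
\varepsilon\leq\sqrt\eta\,\big(2\sqrt{1+\varepsilon}+\sqrt\eta\big)+\unm|\lambda|^2+2\delta.
$$
Thus $\varepsilon\leq\varepsilon_0$ if $c$ is a small enough universal constant, and Theorem \ref{gap} implies that $\kg=\lgo$.

Let $\sg=(\lgo\cap\sg)\oplus\ag_1\oplus\ngo_1$ be an Iwasawa decomposition. Let $\rg$ and $\rg'$ be the preimages in $\ggo$ of $\ag\oplus\ag_1\oplus\ngo_1$ and $\ngo_1$, respectively. Then $\rg$ is solvable, $\rg'$ is a nilpotent ideal of $\rg$, and $\ggo=\kg\oplus\rg$. The simply connected group $R$ with Lie algebra $\rg$ acts isometrically on $M$ with an open orbit, and hence transitively. So $M=R/\Gamma$ with $\Gamma$ discrete, and the first assertion follows.

Suppose now that $D=0$, so that $\Ricci<0$. Let $y\in\Gamma$. Then $\Ad(y)$ is orthogonal on $\rg\simeq T_oM$, and its eigenvalues have modulus one. Consider the image of $y$ in the vector group $R/\exp(\rg')\simeq\ag\oplus\ag_1$. The eigenvalues on $\ngo_1$ show that its $\ag_1$-component is zero. Those on the $W_j$ then show that its $\ag$-component is zero too. Thus $y=\exp X$ with $X\in\rg'$. Being unipotent and orthogonal, $\Ad(y)$ is the identity, and so $X$ is central in $\rg$. By \eqref{ricci}, applied to $R$, we have $\Ricci(X,X)\geq0$. Hence $X=0$ and $\Gamma$ is trivial.
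\end{proof}

\begin{proof}[Proof of Theorem \ref{unim}]
Here $D=0$ and $H=0$, so $F=0$, and $|\beta^+|\leq c<1$ by Lemma \ref{small}. If $\ngo\ne0$, then $\beta^+$ has an eigenvalue $\geq1$ by Theorem \ref{strata}, (i). Therefore $\ngo=0$ and $\ggo$ is semisimple. Lemma \ref{exist} and Theorem \ref{gap}, with $\gamma=0$, show that $\kg$ is the fixed subalgebra of a Cartan involution. Thus $M$ is locally symmetric of noncompact type, and it is simply connected by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pinch}]
The Hilbert--Schmidt norm of $\Ricci+I$ is at most $\sqrt n$ times its operator norm. Part (i) follows from Theorem \ref{main}, since $s\leq d\leq n$. In part (ii), the universal cover is homogeneous by \cite{Sng}. Its isometry group contains a cocompact lattice and is therefore unimodular, so Theorem \ref{unim} applies to the identity component.
\end{proof}

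\section{Construction of almost Einstein examples}\label{exa}

The first family shows that the bound in Theorem \ref{main} must decay at least like $d^{-3/2}$. We obtain it by degenerating a group with compact Levi factor to a solvable one, an idea used in \cite{Wll} to produce negative Ricci curvature.

\begin{proposition}
For every $n\geq16$, there is a Lie group diffeomorphic to $S^3\times\RR^{n-3}$, with abelian nilradical of dimension $n-4$, which has a left-invariant metric such that $|\Ricci+I|\lesssim n^{-3/2}$ and all the Ricci eigenvalues are $-1+O(n^{-2})$.
\end{proposition}

\begin{proof}
Write $d=n-4=6m+l$ with $0\leq l<6$. Let $e$, $f=e^*$, $h=[e,f]$ be the standard $\mathfrak{sl}_2$-triple acting irreducibly on $\CC^m$. As real operators, $|e|^2=\tfrac13(m^3-m)$ and $|h|^2=2|e|^2$.

Let $X_1,X_2,X_3$ be a basis of $\sug(2)$ with $[X_j,X_{j+1}]=2X_{j+2}$, where indices are taken modulo $3$. Given $u>0$, let $\sug(2)$ act on the $k$-th copy of $\CC^m$ in $\ngo=(\CC^m)^3\oplus\RR^l$ by
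$$
X_k\mapsto ih,\qquad X_{k+1}\mapsto ue-u^{-1}f,\qquad X_{k+2}\mapsto i(ue+u^{-1}f),
$$
and trivially on $\RR^l$. Let $Y_0$ act on $\ngo$ by $d^{-1/2}I$, and consider the resulting group $(\RR\times\SU(2))\ltimes\ngo$. We use the standard inner product on $\ngo$, and declare the vectors $Y_0$ and $Y_j=X_j/(u|e|)$ to be orthonormal and orthogonal to $\ngo$.

By \eqref{ricci}, the Ricci operator preserves $\ngo$. By \eqref{blockn} and \eqref{blockh}, its blocks are $-I+\unm\tau$ and $\Ricci_\ug-C$. As $u\to\infty$, we have $\Ricci_\ug\to0$, and the actions of $Y_k,Y_{k+1},Y_{k+2}$ on the $k$-th copy converge to $0$, $e/|e|$ and $ie/|e|$. Therefore $C\to I$, and $\unm\tau\to h/|e|^2$ on each copy. The limit of $\Ricci+I$ has squared norm $18/(m^3-m)$ and operator norm $3/(m^2+m)$, so any large $u$ will do.
\end{proof}

The second family shows that Corollary \ref{pinch}, (ii) is optimal up to the value of $c$.

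\begin{proposition}
For all large odd $n$, there are closed locally homogeneous $n$-manifolds, not locally symmetric, whose Ricci eigenvalues are $-1+O(n^{-1/2})$.
\end{proposition}

\begin{proof}
Let $n=2m+1$ and $M=\SO_0(m,2)/\SO(m)$, with $\mg=\sog(2)\oplus\RR^m\oplus\RR^m$. Take the metric given by $t$, $y$ and $y'$ times $\unm\tr XX^t$ on the three summands. It is invariant under the sign changes of the last two coordinates of $\RR^{m+2}$, so its Ricci operator is a scalar on each summand. Formula \eqref{ricdiag} gives the eigenvalues
$$
\frac{m(t^2-(y-y')^2)}{2tyy'},\qquad-\frac{m-1}{y}+\frac{y^2-(y'+t)^2}{2tyy'},\qquad-\frac{m-1}{y'}+\frac{y'^2-(y+t)^2}{2tyy'}.
$$
For $y=1+m^{-1/2}$, $y'=1-m^{-1/2}$ and $t=2/m$, the first one is $-m$ and the other two are $-m+O(\sqrt m)$. After rescaling we get the required pinching.

The space $M$ has compact quotients by \cite{Brl}. It is not simply connected, whereas a homogeneous manifold with nonpositive sectional curvature and negative Ricci curvature is (see \cite{Kby}). So $M$ is not locally symmetric.
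\end{proof}

\section{Appendix: The stratum label of a nilpotent Lie algebra}\label{git}

We state here what is needed from the moment map stratification of the space of Lie brackets.

\begin{theorem}\label{strata}
Let $(\ngo,\mu)$ be a nilpotent Lie algebra with an inner product. There is a symmetric operator $\beta^+$ on $\ngo$ such that:
\begin{itemize}
\item[(i)] $\beta^+$ is positive definite and $|\beta^+|^2=\tr\beta^+$.
\item[(ii)] $\la\mathrm{M}_\mu,\beta^+\ra\geq0$.
\item[(iii)] $\tr\beta^+A=\tr A$ and $\la\beta^+,[A,A^t]\ra\geq0$ for every $A\in\Der(\mu)$.
\item[(iv)] There is a bracket $\mu_0$ in the closure of $\Gl(\ngo)\cdot\mu$ with $\mathrm{M}_{\mu_0}=\beta^+-I$ and $\beta^+\in\Der(\mu_0)$.
\end{itemize}
\end{theorem}

For $\mu=0$ one takes $\beta^+=I$. Otherwise $\beta^+=I+\beta/|\beta|^2$, where $\beta$ is the label of the stratum of $\mu$, written in a suitable orthonormal basis and normalized by $\tr\beta=-1$. Parts (i)--(iii) come from \cite{standard}; they are collected in \cite[Appendix]{LL}. Part (iv) expresses the fact that the negative gradient flow of the squared norm of the moment map takes every point of the stratum to a critical point whose moment map is conjugate to $\beta$ (see \cite{HSS,BL21}).

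\begin{lemma}\label{betamin}
If $\ngo$ has dimension $d$ and nilpotency step $s$, then $\beta^+\geq(1+s^2d)^{-1}I$.
\end{lemma}

\begin{proof}
We work with the bracket $\mu_0$, whose step is at most $s$. Let $X$ be a unit eigenvector for the smallest eigenvalue $b$ of $\beta^+$. Since $\beta^+$ is a positive derivation, $\ngo'=X^\perp$ contains the derived algebra and is therefore an ideal. Let $\mu'$ be its bracket, and set $A=\ad X|_{\ngo'}$. By \eqref{M},
$$
b-1=-\unm|A|^2,\qquad(\beta^+-I)|_{\ngo'}=\mathrm{M}_{\mu'}+\unm[A,A^t].
$$
We may thus assume that $A\ne0$. Pair the second equation with $[A,A^t]$, and use \eqref{der} and $[\beta^+,A]=bA$. This gives
$$
|[A,A^t]|^2\leq2b|A|^2.
$$
Now $A^s=0$. Let $Z$ be the symmetric operator on $\ngo'$ which equals $j$ on the orthogonal complement of $A^{j+1}\ngo'$ in $A^j\ngo'$, for $0\leq j<s$. Then
$$
|A|^2\leq\la[Z,A],A\ra=\la Z,[A,A^t]\ra\leq s\sqrt d\,|[A,A^t]|.
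$$
Combining the two inequalities, we get $2(1-b)=|A|^2\leq2bs^2d$, as claimed.
\end{proof}

\begin{thebibliography}{BFG+}

\bibitem[AL]{AL} R. M. Arroyo, R. A. Lafuente, The Alekseevskii conjecture in low dimensions, {\it Math. Ann.} {\bf 367} (2017), 283--309.

\bibitem[Be]{Bss} A. Besse, {\it Einstein manifolds}, Springer-Verlag, 1987.

\bibitem[B\"o]{Bhm} C. B\"ohm, On the long time behavior of homogeneous Ricci flows, {\it Comment. Math. Helv.} {\bf 90} (2015), 543--571.

\bibitem[BL1]{BL21} C. B\"ohm, R. A. Lafuente, Real geometric invariant theory, in {\it Differential geometry in the large}, London Math. Soc. Lecture Note Ser. {\bf 463}, 2021.

\bibitem[BL2]{BL22} C. B\"ohm, R. A. Lafuente, Homogeneous Einstein metrics on Euclidean spaces are Einstein solvmanifolds, {\it Geom. Topol.} {\bf 26} (2022).

\bibitem[BL3]{BL23} C. B\"ohm, R. A. Lafuente, Non-compact Einstein manifolds with symmetry, {\it J. Amer. Math. Soc.} {\bf 36} (2023).

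\bibitem[BLS]{BLS} C. B\"ohm, R. A. Lafuente, M. Simon, Optimal curvature estimates for homogeneous Ricci flows, {\it Int. Math. Res. Not.} (2019), no. 14.

\bibitem[Bo]{Brl} A. Borel, Compact Clifford--Klein forms of symmetric spaces, {\it Topology} {\bf 2} (1963), 111--122.

\bibitem[BFG+]{BFG} P. B\"urgisser, C. Franks, A. Garg, R. Oliveira, M. Walter, A. Wigderson, Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes, {\it Proc. FOCS} 2019.

\bibitem[DL]{DL} I. Dotti, M. L. Leite, Metrics of negative Ricci curvature on $\mathrm{SL}(n,\RR)$, $n\geq3$, {\it J. Differential Geom.} {\bf 17} (1982), 635--641.

\bibitem[ES]{ES} J. Eells, J. H. Sampson, Harmonic mappings of Riemannian manifolds, {\it Amer. J. Math.} {\bf 86} (1964), 109--160.

\bibitem[H]{Hbr} J. Heber, Noncompact homogeneous Einstein spaces, {\it Invent. Math.} {\bf 133} (1998), 279--352.

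\bibitem[HSS]{HSS} P. Heinzner, G. W. Schwarz, H. St\"otzel, Stratifications with respect to actions of real reductive groups, {\it Compos. Math.} {\bf 144} (2008), 163--185.

\bibitem[J]{Jbl} M. Jablonski, Homogeneous Ricci solitons, {\it J. Reine Angew. Math.} {\bf 699} (2015), 159--182.

\bibitem[JP]{JP} M. Jablonski, P. Petersen, A step towards the Alekseevskii conjecture, {\it Math. Ann.} {\bf 368} (2017), 197--212.

\bibitem[K]{Kby} S. Kobayashi, Homogeneous Riemannian manifolds of negative curvature, {\it T\^ohoku Math. J.} {\bf 14} (1962), 413--415.

\bibitem[LL]{LL} R. Lafuente, J. Lauret, Structure of homogeneous Ricci solitons and the Alekseevskii conjecture, {\it J. Differential Geom.} {\bf 98} (2014), 315--347.

\bibitem[L]{standard} J. Lauret, Einstein solvmanifolds are standard, {\it Ann. of Math.} {\bf 172} (2010), 1859--1877.

\bibitem[N]{Nkn} Yu. G. Nikonorov, On the Ricci curvature of homogeneous metrics on noncompact homogeneous spaces, {\it Siberian Math. J.} {\bf 41} (2000), 349--356.

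\bibitem[S]{Sng} I. M. Singer, Infinitesimally homogeneous spaces, {\it Comm. Pure Appl. Math.} {\bf 13} (1960), 685--697.

\bibitem[W]{Wll} C. Will, Negative Ricci curvature on some non-solvable Lie groups, {\it Geom. Dedicata} {\bf 186} (2017), 181--195.

\end{thebibliography}

\end{document}
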